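\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\LCS}{\mathrm{LCS}}
\newcommand{\EDIT}{\mathrm{EDIT}}
\newcommand{\DTWD}{\mathrm{DTWD}}
\newcommand{\Fill}{\mathsf{Fill}}
\newcommand{\Clear}{\mathsf{Clear}}
\newcommand{\Drop}{\mathsf{Drop}}
\newcommand{\Lift}{\mathsf{Lift}}
\newcommand{\Test}{\mathsf{Test}}

\title{Quadratic-Time Hardness of LCS \\ from Quantified Boolean Formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dynamic programming computes the longest common subsequence (LCS), the edit distance and the dynamic time warping distance (DTWD) of two sequences of length $N$ in $O(N^2)$ time. The standard evidence that this is nearly optimal comes from satisfiability problems. The hypothesis on which that evidence was first built, SETH, has recently been reported to be false.

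We base the quadratic barrier on the canonical PSPACE-complete problem instead. An $O(N^{2-\eps})$ time algorithm for the LCS or the edit distance of binary sequences, or for DTWD over three symbols, would decide every quantified Boolean formula with $n$ variables and size $s$ in time $2^{(1-\eps^2/3)n}\poly(s)$. The savings do not depend on the number of quantifier alternations.

The same gadgets give an equivalence. On sequences in which every symbol occurs in every window of length $N^{o(1)}$, computing the LCS and computing the edit distance have the same exponent, and this exponent is the same for binary and for larger alphabets.
\end{abstract}

\section{Introduction}

Comparing two sequences is a basic task in computational biology, text processing and the analysis of time series. The common similarity measures are all computed by filling a table with one entry for each pair of positions, and no method is known that improves on this by a polynomial factor. In 2015 this was explained by reductions from CNF-SAT~\cite{BI15,ABV15,BK15}. Such an explanation is only as convincing as the problem it starts from, and the algorithms for satisfiability have recently improved dramatically. It is therefore natural to ask whether the quadratic barrier rests on anything beyond the difficulty of searching for a satisfying assignment. We show that it does. A faster algorithm for any of these measures would also speed up the evaluation of two-player games with any number of rounds.

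\paragraph{LCS and Edit-Distance.}
The LCS of two sequences is the length of a longest sequence obtainable from both by deletions. Their edit distance is the least number of insertions, deletions and substitutions turning one into the other. For constant alphabets, the bound $O(N^2/\log^2 N)$ of Masek and Paterson~\cite{MP80} is still the best known for both. Approximation has turned out to be easier~\cite{MR26}, and edit distance can now be $(1+\eps)$-approximated in almost-linear time~\cite{Ope26}. This paper concerns exact computation.

\paragraph{DTWD.}
Dynamic time warping traverses two sequences simultaneously at varying speeds, and pays for the distance between the two current symbols at each step. It is widely used for signals, and its worst-case running time is also essentially quadratic.

\paragraph{Hardness assumption.}
The first lower bounds for these problems assumed the Strong Exponential Time Hypothesis (SETH), or the orthogonal-vectors conjectures that follow from it. In the autumn of 2026 the 3SUM and APSP hypotheses~\cite{AV26} and the hyperclique hypothesis~\cite{Fis26,CIMY26} were refuted. Refutations of SETH and even ETH were announced by OpenAI and by Anthropic; see the accounts in~\cite{Fis26,CIMY26}. These developments motivate our work, but no proof below depends on them. We use the following assumption about quantified Boolean formulas (QBF).

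\begin{conjecture}\label{conj}
For no $\delta>0$ is there an algorithm that decides, in time $2^{(1-\delta)n}\poly(s)$, whether $Q_nz_n\cdots Q_1z_1\,\varphi$ is true, where each $Q_i$ is $\exists$ or $\forall$ and $\varphi$ is a Boolean formula of size $s\ge n$.
\end{conjecture}

Satisfiability is the special case in which all quantifiers are existential. Thus Conjecture~\ref{conj} follows from the hardness of satisfiability for formulas of size $2^{o(n)}$. It also follows from the hardness of satisfiability for nondeterministic branching programs of size $2^{o(\sqrt n)}$, since these can be written as such formulas. We know of no implication in the other direction. A satisfiability algorithm helps with one block of like quantifiers, and there may be $\sqrt n$ blocks of $\sqrt n$ variables each. Randomized pruning of the game tree saves a factor $2^{\Omega(q)}$ on formulas with $q$ blocks~\cite{SW15}, which is not enough when $q=o(n)$.

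\paragraph{Previous work.}
Backurs and Indyk~\cite{BI15} proved the SETH lower bound for Edit-Distance. Abboud, Backurs and Vassilevska Williams~\cite{ABV15}, whose paper is our starting point, proved it for LCS and DTWD. Bringmann and K\"unnemann~\cite{BK15} did so independently, and obtained binary alphabets for LCS and Edit-Distance. Abboud, Hansen, Vassilevska Williams and Williams~\cite{AHVW16} replaced CNFs by the formulas and branching programs mentioned above. To our knowledge, theirs are the weakest satisfiability assumptions known to give a quadratic lower bound. Abboud and Bringmann~\cite{AB18} reduced the overhead for formulas.

The work closest to our construction concerns quantum algorithms. Buhrman, Patro and Speelman~\cite{BPS21} reduce to Edit-Distance a path problem on the table of all values of a branching program. Ambainis et al.~\cite{Amb20} prove query lower bounds by placing composed functions in a directed grid. The drawing of a formula as a planar reachability problem is classical; see~\cite{ABCDR09}.

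Less is known about reductions between the measures. Edit-Distance reduces in linear time to LCS~\cite{Tis08} and to DTWD~\cite{Kus19}, with one extra symbol. Bhattacharya, Dey, Goldenberg and Kouck\'y~\cite{BDGK24} give reductions from LCS to Edit-Distance and from large alphabets to small ones. These are either approximate or increase the length polynomially.

\subsection{Our results}

Our main result is that a truly sub-quadratic algorithm for any of the three measures refutes Conjecture~\ref{conj}.

\begin{theorem}\label{thm:main}
Let $0<\eps\le 1$, and suppose that one of the following can be computed in $O(N^{2-\eps})$ time on sequences of length at most $N$:
\begin{itemize}
\item LCS over an alphabet of size $2$,
\item Edit-Distance over an alphabet of size $2$,
\item DTWD over symbols from an alphabet of size $3$.
\end{itemize}
Then every quantified Boolean formula with $n$ variables and size $s$ can be decided in time $2^{(1-\delta)n}\poly(s)$, where $\delta=\eps^2/(2+\eps)$. The resulting algorithm is deterministic if the assumed one is.
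\end{theorem}

For satisfiability, and for the fully alternating prefix $\exists\forall\exists\forall\cdots$, the proof gives $\delta=\eps/2$. In particular, the theorem contains the consequences for formula and branching-program satisfiability that~\cite{AHVW16} derives from a truly sub-quadratic algorithm.

There is also a consequence inside polynomial time. For first-order sentences with $k$ quantifiers in an arbitrary pattern, the best bounds we know on $V$-vertex graphs have the form $V^{k-O(1)}$~\cite{Wil14}.

\begin{corollary}\label{cor:fo}
Under the hypothesis of Theorem~\ref{thm:main}, every fixed prenex first-order sentence with $k$ quantifiers can be decided on $V$-vertex graphs in time $O(V^{(1-\delta)k+c})$, where $c$ is an absolute constant.
\end{corollary}

Next, we turn to the relation between the measures. Call a sequence over $\Sigma$ \emph{$R$-dense} if each of its substrings of length $R$ contains every symbol of $\Sigma$. A random sequence over a constant alphabet is $O(\log N)$-dense with high probability. The binary instances in Theorem~\ref{thm:main} are $\poly(s)$-dense.

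\begin{theorem}\label{thm:equiv}
Let $x,y$ be $R$-dense sequences of total length $N$. Computing $\LCS(x,y)$ or $\EDIT(x,y)$ reduces, in time $N\cdot\poly(R)$, to one computation on two binary $\poly(R)$-dense sequences of length $N\cdot\poly(R)$. That computation may be either LCS or Edit-Distance.
\end{theorem}

So on $N^{o(1)}$-dense inputs, the two measures have the same exponent, and it does not depend on the alphabet.

Both theorems are reductions. They do not decide whether LCS has a truly sub-quadratic algorithm. We were also unable to remove the density assumption from Theorem~\ref{thm:equiv}.

\subsection{Technical contribution}

In a reduction from satisfiability, the witness is one pair of gadgets, and the rest of the alignment only serves to select that pair. A winning strategy in a game is exponentially large, so we must represent it by the whole alignment. We assign the moves of the universal player to the direction along the alignment. We assign moves of the existential player to the direction across it, as long as there is enough room to move sideways. The remaining existential moves are handled one after the other, using two bypass lanes. No constant factor is lost per quantifier, which is why the number of alternations does not matter. For a general prefix, we choose between the formula and its negation and decide how many outer variables to enumerate. Williams~\cite{Wil16} makes similar choices in an interactive proof for QBF.

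To carry out this plan in two binary sequences $X,Y$, we use a gadget without weights or nested padding. The LCS is at most the number of ones in $X$ plus the number of zeros in $Y$. Asking whether this bound is attained turns the choice of run lengths into hard constraints on the alignment. The condition resembles Winkler's compatibility of binary sequences~\cite{Gac04}. It lets us express subsequence matching with bounded gaps, a problem whose hardness under Orthogonal Vectors was studied by Day, Kosche, Manea and Schmid~\cite{DKMS22}.

\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$, and $\circ$ and $\bigcirc$ denote concatenation. For a statement $E$, the value $[E]$ is $1$ if $E$ holds and $0$ otherwise.

\subsection{Formal definitions of the similarity measures}

\begin{definition}[LCS]
An \emph{alignment} of $X$ and $Y$ is a set of index pairs $(i_t,j_t)$, strictly increasing in both coordinates, with $X[i_t]=Y[j_t]$. The two symbols of a pair are \emph{partners}. $\LCS(X,Y)$ is the largest size of an alignment.
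\end{definition}

\begin{definition}[Edit-Distance]
$\EDIT(X,Y)$ is the least number of insertions, deletions and substitutions of single symbols that transform $X$ into $Y$.
\end{definition}

The symbols left untouched by a transformation form an alignment, and every other symbol of $Y$ requires its own operation. Hence
\begin{equation}\label{eq:edit}
\EDIT(X,Y)\ge |Y|-\LCS(X,Y).
\end{equation}

\begin{definition}[DTWD over symbols]
A traversal starts with a marker on the first symbol of each sequence, advances one or both markers in each step, and ends on the two last symbols. Its cost is the number of visited configurations in which the two marked symbols differ. $\DTWD(X,Y)$ is the least cost of a traversal.
\end{definition}

\subsection{Quantified formulas and two path problems}

A formula has binary AND and OR gates, and its leaves are literals or constants. Its size is the number of leaves. In $\Phi=Q_nz_n\cdots Q_1z_1\,\varphi$, the variable $z_1$ is innermost. Let $S(h)$ be the number of universal quantifiers among $Q_1,\dots,Q_h$ minus the number of existential ones, with $S(0)=0$. The \emph{imbalance} of $\Phi$ is
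\[
\rho(\Phi)=S(n)-\min_{0\le u\le n}S(u).
\]
This is the largest excess of $\forall$ over $\exists$ in an initial segment of the quantifier prefix.

Our reduction passes through the following two problems.

\begin{definition}[Formula Path]
Given a formula $F(a,b)$ on two groups of variables, assignments $a_1,\dots,a_L$ to the first group and $b_1,\dots,b_M$ to the second, are there indices $1=j_1<\dots<j_L=M$ with $j_{i+1}-j_i\le 3$ and $F(a_i,b_{j_i})=1$ for all $i$?
\end{definition}

\begin{definition}[Gapped Matching]
Given a \emph{pattern} $\alpha_1,\dots,\alpha_m\in[D]$, positive \emph{gap bounds} $g_1,\dots,g_{m-1}$, and a \emph{text} $\beta_1,\dots,\beta_N\subseteq[D]$, are there indices $1=j_1<\dots<j_m=N$ with $j_{i+1}-j_i\le g_i$ and $\alpha_i\in\beta_{j_i}$ for all $i$?
\end{definition}

\section{Hardness for LCS and Edit-Distance}

In this section we prove the first two items of Theorem~\ref{thm:main}. They will follow from the next reduction.

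\begin{theorem}\label{thm:red}
Given a quantified formula $\Phi$ with $n$ variables and size $s$, one can construct in time $2^{(n+\rho(\Phi))/2}\poly(s)$ binary sequences $X,Y$ and an integer $\mu$ such that
\[
\Phi\text{ is true}\iff \LCS(X,Y)=\mu\iff\EDIT(X,Y)=|Y|-\mu .
\]
\end{theorem}

\subsection{Reducing Gapped Matching to LCS}\label{sec:gadgets}

Fix integers $D\ge1$ and $G\ge2$. For $\alpha\in[D]$ and $\beta\subseteq[D]$, define the \emph{block} $P(\alpha)$ and the \emph{cell} $T(\beta)$ by
\[
P(\alpha)=1^{5G}\circ\bigcirc_{c=1}^D\Big(0\circ 1^{(3+[c=\alpha])G}\Big),\qquad
T(\beta)=1^{6G-1}\circ\bigcirc_{c=1}^D\Big(0\circ 1^{(4+[c\in\beta])G-1}\Big).
\]
Each has $D+1$ runs of ones, separated by single zeros. If $\alpha\in\beta$, then every run of $T(\beta)$ is at least $G-1$ longer than the corresponding run of $P(\alpha)$.

In Section~\ref{sec:equiv} we will also need the \emph{toll cell} $U$, which is $T([D])$ with its first zero doubled. We say that $T(\beta)$ \emph{accepts} the elements of $\beta$, and that $U$ accepts all of $[D]$.

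Consider sequences
\[
X=0^{\gamma_0}\circ P(\alpha_1)\circ0^{\gamma_1}\circ\cdots\circ P(\alpha_m)\circ0^{\gamma_m},\qquad
Y=C_1\circ0\circ C_2\circ0\circ\cdots\circ0\circ C_N,
\]
where $0\le\gamma_i<G$ and each $C_j$ is an ordinary cell or a toll cell. We call the strings $0^{\gamma_i}$ the \emph{gaps} of $X$. Let $\mu$ be the number of ones in $X$ plus the number of zeros in $Y$.

A \emph{defect} of an alignment is an unmatched one of $X$ or an unmatched zero of $Y$. An alignment with $\Delta$ defects has exactly $\mu-\Delta$ pairs, so $\LCS(X,Y)\le\mu$.

A \emph{placement} is a choice of cells $j_1<\dots<j_m$ with the following properties. The cell $C_{j_i}$ accepts $\alpha_i$. The sequence $Y$ has at most $\gamma_i$ zeros between $C_{j_i}$ and $C_{j_{i+1}}$, at most $\gamma_0$ zeros before $C_{j_1}$, and at most $\gamma_m$ zeros after $C_{j_m}$. The \emph{cost} of a placement is the number of toll cells it chooses.

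\begin{lemma}\label{lem:place}
If there is a placement of cost $c$, then $\LCS(X,Y)\ge\mu-c$ and $\EDIT(X,Y)\le|Y|-\mu+c$.
\end{lemma}

\begin{proof}
We transform $X$ into $Y$, turning the $i$-th block into $C_{j_i}$. In each gap, keep as many zeros as $Y$ has in the corresponding place, and replace the others by ones. The new ones are attached to the first run of the next block; in the last gap they are attached to the last run of the last block. Each run grows by at most $G-1$, so it is still no longer than its target. Now insert all missing ones, and insert the extra zero of each chosen toll cell. The result is $Y$.

The untouched symbols include all ones of $X$, and they account for all but $c$ zeros of $Y$. They form an alignment of size $\mu-c$. Every operation produced one of the other symbols of $Y$, so there were $|Y|-(\mu-c)$ operations.
\end{proof}

For the converse, fix an alignment. Call a block \emph{clean} if all its ones are matched, and so is every zero of $Y$ lying between the partners of its first and last one.

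\begin{lemma}\label{lem:clean}
An alignment with $\Delta$ defects has at least $m-\Delta$ clean blocks. A clean block $P(\alpha)$ is matched, run by run, into a single ordinary cell that accepts $\alpha$, and different clean blocks use different cells. If $\Delta=0$, these cells form a placement of cost $0$.
\end{lemma}

\begin{proof}
A block that is not clean either contains an unmatched one, or has all its ones matched and spans an unmatched zero of $Y$. The spans of different blocks are disjoint, so these defects are distinct. This proves the first statement.

Consider a clean block. Every zero of $Y$ in its span is matched to a zero inside the block. Therefore each run of ones of the block is matched within a single run of $Y$. Two runs cannot share a run of $Y$, because together they have at least $6G$ ones and no run of $Y$ is longer than $6G-1$. Consecutive runs of the block have just one zero between them. So they go to consecutive runs of $Y$ that are separated by exactly one zero.

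The first run of the block has length $5G$, and only the first run of a cell is that long. Hence the block is matched, run by run, into one cell. This is not a toll cell, whose first two runs are separated by two zeros. Write it as $T(\beta)$. The run of the block indexed by $\alpha$ has length $4G$, which forces $\alpha\in\beta$. Two blocks cannot use the same cell, since their first runs do not fit together.

Finally, if $\Delta=0$, then all blocks are clean and all zeros of $Y$ are matched. The zeros of $Y$ between two consecutive chosen cells must have their partners in the corresponding gap of $X$. The same holds at the two ends. This gives a placement.
\end{proof}

\begin{lemma}\label{lem:gm}
Given an instance of Gapped Matching with gap bounds at most $g$, one can construct in time $O((m+N)D^2g)$ binary sequences $X,Y$ and an integer $\mu$ such that the following are equivalent: the answer is yes; $\LCS(X,Y)=\mu$; $\EDIT(X,Y)=|Y|-\mu$.
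\end{lemma}

\begin{proof}
Take $C_j=T(\beta_j)$, $G=g(D+1)$, $\gamma_0=\gamma_m=0$, and $\gamma_i=(g_i-1)(D+1)+1$ for $0<i<m$. Between cells $j<j'$ there are exactly $(j'-j-1)(D+1)+1$ zeros. Thus the placements are exactly the solutions of the instance, and they all have cost $0$.

If there is a solution, Lemma~\ref{lem:place}, the bound $\LCS(X,Y)\le\mu$ and~\eqref{eq:edit} give both equalities. If $\EDIT(X,Y)=|Y|-\mu$, then $\LCS(X,Y)=\mu$ by~\eqref{eq:edit}. If $\LCS(X,Y)=\mu$, then Lemma~\ref{lem:clean} gives a solution.
\end{proof}

\subsection{Reducing Formula Path to Gapped Matching}

We first express a formula by constraints that resemble gap bounds. A \emph{ladder} of height $Q$ is a sequence of sets $R_1,\dots,R_p\subseteq\{0,\dots,Q\}$, called \emph{rungs}. Each rung is either fixed or is selected from two given sets by the value of a single variable. A \emph{climb} is a sequence $q_0=Q,q_1,\dots,q_p$ with $q_t\in R_t$ and $q_t\le q_{t-1}+1$ for all $t\in[p]$.

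\begin{lemma}\label{lem:ladder}
From a formula $F$ of size $s$ one can construct in polynomial time a ladder of height $Q=2s$, with $p=O(s^2)$ rungs and $R_p=\{Q\}$, that has a climb exactly when $F$ is true.
\end{lemma}

\begin{proof}
Being higher never hurts, so it suffices to follow the largest attainable height. A rung $R$ that contains $0$ maps the height $q$ to $\max\{q'\in R:q'\le q+1\}$. Let $E$ be the set of even heights; the rung $E$ fixes every even height. For even $\ell<h$ we use two operations.
\begin{itemize}
\item $\Drop(\ell,h)$ is the rung $E\setminus(\ell,h]$. It maps the even heights in $(\ell,h]$ to $\ell$ and fixes the other even heights.
\item $\Lift(\ell,h)$ consists of $h-\ell$ copies of the rung $E\cup[\ell,h]$. It maps the even heights in $[\ell,h]$ to $h$ and fixes the other even heights.
\end{itemize}
For a formula $f$ of size $|f|$ and an even $h$ with $2|f|\le h\le Q$, put $\ell=h-2|f|$. We build a sequence of rungs $\Test(f,h)$ that maps $h$ to $h$ if $f$ is true and to $\ell$ if $f$ is false. It will also fix every even height that is at most $\ell$ or larger than $h$.

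If $f$ is a leaf, use the rung $E$ when the leaf is true and $\Drop(h-2,h)$ when it is false.

If $f=f_1\wedge f_2$, use
\[
\Test(f_1,h),\ \Drop(\ell,h-2),\ \Test(f_2,h),\ \Drop(\ell,h-2).
\]
A failure of either test sends the height to $\ell$, where it stays.

If $f=f_1\vee f_2$, let $h'=h-2|f_1|$ and use
\[
\Test(f_1,h),\ \Test(f_2,h'),\ \Lift(h',h).
\]
If $f_1$ is true, the height stays at $h$. Otherwise it falls to $h'$. From there it returns to $h$ if $f_2$ is true, and falls to $\ell$ if not.

In all three cases, the even heights at most $\ell$ or above $h$ are fixed. Each gate adds $O(s)$ rungs. The ladder is $\Test(F,Q)$ followed by the rung $\{Q\}$. Before this last rung the height is $Q$ if $F$ is true and $0$ otherwise, and $Q\ge2$.
\end{proof}

\begin{lemma}\label{lem:fp}
Formula Path with lists of lengths $L,M$ and a formula of size $s$ reduces to Gapped Matching with pattern length $L\cdot\poly(s)$, text length $M\cdot\poly(s)$, and with $D$ and all gap bounds at most $\poly(s)$. The reduction takes time $(L+M)\poly(s)$.
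\end{lemma}

\begin{proof}
Take the ladder of Lemma~\ref{lem:ladder}, and let $H=Q+1$ and $B=pH+1$. The labels will be the pairs $(t,e)$ with $0\le t\le p$ and $e\in\{0,1\}$.

The text has one \emph{section} of $B$ positions for each $j\in[M]$, with offsets $0,\dots,pH$. Offset $0$ represents height $Q$ at stage $0$, and its set is $\{(0,0)\}$. For $t\in[p]$ and $0\le q\le Q$, offset $tH-Q+q$ represents height $q$ at stage $t$. Its set consists of the labels $(t,e)$ for which $q\in R_t$. Here, if $R_t$ depends on a variable of $b$, that variable is read from $b_j$. If $R_t$ depends on a variable of $a$, that variable is given the value $e$.

The pattern has one \emph{group} $(0,0),(1,e_1),\dots,(p,e_p)$ for each $i\in[L]$. The bit $e_t$ is the value in $a_i$ of the variable on which $R_t$ depends, or $0$ if $R_t$ depends on no variable of $a$. The gap bounds are $H+1$ inside a group and $2B+1$ between groups.

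Within a section, the distance from height $q$ at stage $t-1$ to height $q'$ at stage $t$ is $H+q'-q\ge1$. This is at most $H+1$ exactly when $q'\le q+1$. The distance to stage $t$ of a later section is at least $B+1>H+1$. Thus a group is always matched inside one section, and group $i$ can be matched in section $j$ exactly when the ladder has a climb on $(a_i,b_j)$. By Lemma~\ref{lem:ladder}, this means $F(a_i,b_j)=1$.

Since $R_p=\{Q\}$, a matched group starts at the first position of its section and ends at the last. The distance from the end of section $j$ to the start of section $j'>j$ is $(j'-j-1)B+1$. This is at most $2B+1$ exactly when $j'-j\le3$. Finally, the endpoint conditions place the first group in section $1$ and the last group in section $M$.
\end{proof}

\subsection{Reducing QBF to Formula Path}

We now lay out the game tree. Let $\Lambda\subseteq[n]$ be a set of indices of existential variables, which we call \emph{lateral}. Put $w(h)=|\Lambda\cap[h]|$ and $\tau(h)=h-w(h)$.

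\begin{lemma}\label{lem:qbf}
Suppose that $w(h)\le\tau(h)$ for all $h$. Then deciding $\Phi$ reduces, in time $2^{\tau(n)}\poly(s)$, to Formula Path with lists of length $O(n^22^{\tau(n)})$ and a formula of size $\poly(s)$.
\end{lemma}

\begin{proof}
We first describe a program that acts on a set of \emph{occupied} integers, and then implement it by paths. We refer to the integers as \emph{lanes}.

Let $K$ be the least power of two with $K\ge2n+2$, and let $W_h=2^{w(h)}K$. For $0\le h\le n$ and $v\in\mathbb Z$, define the interval of lanes
\[
I_{h,v}=\big[\,vW_h+K/2-h,\ (v+1)W_h-K/2+h\,\big].
\]
The intervals of one level $h$ are disjoint; let $J_h$ be their union. Each $I_{0,v}$ is a single lane. If $h\notin\Lambda$, then $I_{h,v}$ is $I_{h-1,v}$ together with one more lane at each end. If $h\in\Lambda$, then $I_{h,v}$ contains $I_{h-1,2v}$ and $I_{h-1,2v+1}$ and meets no other interval of level $h-1$.

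Let $\zeta$ be an assignment to the non-lateral variables with index above $h$. Set the lateral variables with index above $h$ to the binary digits of $v \bmod 2^{w(n)-w(h)}$, with the least significant digit going to the lowest index. Let $\Phi_h(v,\zeta)$ be the resulting value of $Q_hz_h\cdots Q_1z_1\,\varphi$. For $h\in\Lambda$ we have
\[
\Phi_h(v,\zeta)=\Phi_{h-1}(2v,\zeta)\vee\Phi_{h-1}(2v+1,\zeta).
\]
For $h\notin\Lambda$, it is the AND or the OR of $\Phi_{h-1}(v,\zeta0)$ and $\Phi_{h-1}(v,\zeta1)$, where $\zeta e$ extends $\zeta$ by $z_h=e$.

\paragraph{The program.}
The operation $\Clear(Z)$ makes all lanes in $Z$ unoccupied. The operation $\Fill_h$ fully occupies each level-$h$ interval that contains an occupied lane. The operation $\Fill_h^{\mathrm L}$ does the same for the level-$h$ intervals with their right ends removed, and $\Fill_h^{\mathrm R}$ does it for these intervals with their left ends removed. Let $\mathrm{Left}_h$ and $\mathrm{Right}_h$ be the sets of left and right ends.

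The program $\Pi_0(\zeta)$ clears the lanes $I_{0,v}$ for which $\Phi_0(v,\zeta)$ is false. For $h\ge1$, we define $\Pi_h(\zeta)$ according to the type of $z_h$.
\begin{itemize}
\item Lateral: $\Fill_h$; $\Clear(J_h\setminus J_{h-1})$; $\Pi_{h-1}(\zeta)$; $\Fill_h$.
\item Universal: $\Fill_h$; $\Clear(J_h\setminus J_{h-1})$; $\Pi_{h-1}(\zeta0)$; $\Pi_{h-1}(\zeta1)$; $\Fill_h$.
\item Existential and not lateral:
\begin{align*}
&\Fill_h;\ \Clear(\mathrm{Right}_h);\ \Pi_{h-1}(\zeta0);\ \Fill^{\mathrm R}_h;\ \Clear(J_{h-1});\\
&\Fill^{\mathrm L}_h;\ \Pi_{h-1}(\zeta1);\ \Clear(\mathrm{Left}_h);\ \Fill_h.
\end{align*}
\end{itemize}

\begin{claim}\label{cl:prog}
The program $\Pi_h(\zeta)$ does not affect lanes outside $J_h$. After it runs, $I_{h,v}$ is fully occupied if it initially contained an occupied lane and $\Phi_h(v,\zeta)$ is true. Otherwise it is empty.
\end{claim}

\begin{proof}
We use induction on $h$; the case $h=0$ holds by definition. All operations act separately inside the intervals of level $h$, and an empty interval stays empty. So consider an interval that the first $\Fill_h$ makes full.

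In the lateral case, the two subintervals are full and nothing else in $I_{h,v}$ is occupied when $\Pi_{h-1}$ starts. Afterwards some lane is occupied exactly when one of the two subformulas is true. In the universal case, the single subinterval survives both recursive calls exactly when both subformulas are true. In either case the final $\Fill_h$ gives the claim.

In the third case, the two ends of $I_{h,v}$ lie outside $J_{h-1}$, so the recursive calls do not change them. During the first call the left end is occupied and the right end is not. After $\Fill_h^{\mathrm R}$, the right end is occupied exactly when $\Phi_{h-1}(v,\zeta0)$ is true. The subinterval is then cleared and refilled from the left end, which leaves the right end unchanged. After the second call, the subinterval is occupied exactly when $\Phi_{h-1}(v,\zeta1)$ is true. Clearing the left end and filling now computes the OR of the two values.
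\end{proof}

Start with only the lane $K/2\in I_{n,0}$ occupied. By the claim, this lane is occupied after $\Pi_n$ exactly when $\Phi$ is true.

\paragraph{Implementing the program.}
Represent lane $\lambda$ by the position $2\lambda$. We define sets $A_1,\dots,A_L\subseteq\mathbb Z$ and consider walks with $x_1=K$, $x_i\in A_i$ and $|x_{i+1}-x_i|\le1$. The set $A_1$ consists of all even positions. The remaining sets come from the operations of $\Pi_n$, in order.
\begin{itemize}
\item $\Clear(Z)$ contributes one set, $\{2\lambda:\lambda\notin Z\}$.
\item A fill operation of level $h$ contributes $2W_h+1$ sets. The first $2W_h$ consist of all even positions and those odd positions $2\lambda+1$ for which $\lambda$ and $\lambda+1$ lie in the same interval of the operation. The last consists of the even positions.
\end{itemize}
In a clearing step, a walk on an even position cannot move. During a fill, it cannot enter or leave an interval of the operation. It does have time to reach any lane of its own interval, since that interval has at most $W_h$ lanes. Thus, after each operation, the reachable positions represent exactly the occupied lanes. So $\Phi$ is true exactly when some walk has $x_L=K$.

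There are $2^{\tau(n)-\tau(h)}$ calls of level $h$, each with $O(1)$ operations of its own. Since $w(h)\le\tau(h)$,
\[
L=O\Big(\sum_{h=0}^n2^{\tau(n)-\tau(h)}\,2^{w(h)}K\Big)=O(n^22^{\tau(n)}).
\]

Put $M=2L-1$ and $j_i=x_i+(2i-1-K)$. This is a bijection between the integer sequences with $x_1=x_L=K$ and $|x_{i+1}-x_i|\le1$, and the sequences with $j_1=1$, $j_L=M$ and $j_{i+1}-j_i\in\{1,2,3\}$. It remains to test whether $j-(2i-1-K)\in A_i$ by a small formula.

All the sets $A_i$ are periodic modulo $2W_n$, a power of two. Let $b_j$ be $j\bmod 2W_n$ in binary. Let $a_i$ contain $(2i-1-K)\bmod 2W_n$, the type and level of step $i$, and the current assignment $\zeta$. There are $O(n)$ combinations of type and level. Each bit of $x=j-(2i-1-K)\bmod 2W_n$ has a formula of size $\poly(n)$.

For all steps other than those of $\Pi_0$, membership of $x$ in $A_i$ is decided by the parity of $x$ and by comparing its low-order bits with constants. For $\Pi_0$ we must also evaluate $\varphi$. Its lateral variables are bits of $x$, and its other variables are stored in $a_i$. Substituting and taking an OR over the types gives one formula $F$ of size $s\cdot\poly(n)$.
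\end{proof}

We now choose the lateral variables.

\begin{proof}[Proof of Theorem~\ref{thm:red}]
Go through $h=1,\dots,n$, and put $h$ in $\Lambda$ if $Q_h=\exists$ and $w(h-1)<\tau(h-1)$. Then $d(h)=\tau(h)-w(h)$ is never negative.

Let $r(h)=S(h)-\min_{u\le h}S(u)\ge0$. We show by induction that $d(h)\le r(h)+1$, starting from $d(0)=r(0)=0$. A universal quantifier increases both quantities by $1$. A lateral quantifier decreases $d$ by $1$ and decreases $r$ by at most $1$. Any other existential quantifier gives $d(h)=1$.

Consequently $\tau(n)=(n+d(n))/2\le(n+\rho(\Phi)+1)/2$. Now apply Lemmas~\ref{lem:qbf}, \ref{lem:fp} and~\ref{lem:gm}.
\end{proof}

\subsection{Handling an arbitrary prefix}

Theorem~\ref{thm:red} is useful when the imbalance is small. We show that either $\Phi$ or a large inner part of it has small imbalance, possibly after negation.

\begin{proof}[Proof of Theorem~\ref{thm:main} for LCS and Edit-Distance]
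Fix $h\le n$ and an assignment to $z_n,\dots,z_{h+1}$. The remaining formula has imbalance $S(h)-\min_{u\le h}S(u)$. Its negation has the opposite quantifiers and the same size, and its imbalance is $\max_{u\le h}S(u)-S(h)$. Let $\rho_h$ be the smaller of these two numbers.

Evaluate the outer $n-h$ quantifiers by exhaustive search. At each leaf, apply Theorem~\ref{thm:red} to the better of the two inner formulas, and run the assumed algorithm. Since $2-\eps\ge1$, the construction time is absorbed, and the total time is
\begin{equation}\label{eq:time}
2^{\,n-h+(1-\eps/2)(h+\rho_h)}\,\poly(s).
\end{equation}
A bounded-error algorithm is repeated $O(n)$ times per call, taking the majority answer.

Let $h^*$ be the largest $h$ with $\rho_h=0$; it exists because $\rho_0=0$. The walk $S$ reaches no new minimum or maximum after time $h^*$. Hence $\max_{u\le n}S(u)-\min_{u\le n}S(u)\le h^*$, and so $\rho_n\le h^*/2$.

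If $h^*\ge2\eps n/(2+\eps)$, use $h=h^*$. The exponent in~\eqref{eq:time} is $n-\eps h^*/2\le(1-\delta)n$. Otherwise use $h=n$. The exponent is then at most
\[
\Big(1-\frac\eps2\Big)\Big(1+\frac{\eps}{2+\eps}\Big)n=\Big(1-\frac{\eps^2}{2+\eps}\Big)n=(1-\delta)n.\qedhere
\]
\end{proof}

\section{Hardness for DTWD}

We complete the proof of Theorem~\ref{thm:main} using a known reduction. For a binary sequence $X=x_1\cdots x_m$, let $A(X)=2\,x_1\,2\,x_2\cdots2\,x_m\,2$.

\begin{lemma}[{Kuszmaul~\cite[Section 5]{Kus19}}]\label{lem:dtw}
For all binary sequences $X,Y$, we have $\DTWD(A(X),A(Y))=\EDIT(X,Y)$.
\end{lemma}

The inequality $\EDIT(X,Y)\le\DTWD(A(X),A(Y))$ already appears in~\cite{ABV15}. By Lemma~\ref{lem:dtw}, an $O(N^{2-\eps})$ time algorithm for DTWD over three symbols gives one for binary Edit-Distance. The third item of Theorem~\ref{thm:main} therefore follows from the second.

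\begin{proof}[Proof of Corollary~\ref{cor:fo}]
Fix a surjection from $\{0,1\}^{\lceil\log_2V\rceil}$ onto the vertices. Replace each first-order quantifier by $\lceil\log_2V\rceil$ Boolean quantifiers of the same kind. Each atom concerns at most two vertices, so it has a DNF of size $O(V^2\log V)$. We obtain an equivalent quantified Boolean formula with $2^n\le(2V)^k$ and size $O(V^2\log V)$, where the hidden constant depends on the sentence. Apply Theorem~\ref{thm:main}.
\end{proof}

\section{Equivalence on dense sequences}\label{sec:equiv}

In this section we prove Theorem~\ref{thm:equiv}. The gadgets of Section~\ref{sec:gadgets} can only skip a bounded number of cells at a time. We first show that dense sequences have an optimal alignment without long skips.

\begin{lemma}\label{lem:gaps}
Let $y$ be $R$-dense, and let $z$ be a subsequence of $y$ of length $\ell$, with $|y|<R(\ell+1)$. Then $z$ occurs in $y$ at positions $e_1<\dots<e_\ell$ such that $e_{t+1}-e_t\le2R$ for $0\le t\le\ell$, where $e_0=0$ and $e_{\ell+1}=|y|+1$.
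\end{lemma}

\begin{proof}
Let $r_1<\dots<r_\ell$ be the rightmost occurrence of $z$, and let $r_{\ell+1}=|y|+1$. By density, $r_{t+1}-r_t\le R$ for $1\le t\le\ell$.

For $t=1,\dots,\ell$, let $e_t$ be the last position holding $z_t$ that is at most $\min\{r_t,e_{t-1}+2R\}$. If $r_t\le e_{t-1}+2R$, then $e_t=r_t>e_{t-1}$. Otherwise the $R$ positions ending at $e_{t-1}+2R$ lie inside $y$ and contain $z_t$, so $e_t>e_{t-1}+R$.

Only the last difference remains to be bounded. If the first case ever occurs, then it occurs at all later steps, and $e_{\ell+1}-e_\ell\le R$. If it never occurs, then $e_\ell\ge R\ell$, and again $e_{\ell+1}-e_\ell\le R$.
\end{proof}

We also use the following reduction of Tiskin~\cite{Tis08}, whose short proof we include. Let $\tilde x$ be obtained from $x$ by inserting a new symbol $\$$ before each symbol.

\begin{lemma}\label{lem:tiskin}
$\EDIT(x,y)=|x|+|y|-\LCS(\tilde x,\tilde y)$.
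\end{lemma}

\begin{proof}
Let $f(i,j)$ be the LCS of the first $i$ pairs $\$x_t$ and the first $j$ pairs $\$y_t$. We claim that
\[
f(i,j)=\max\big\{f(i-1,j),\ f(i,j-1),\ f(i-1,j-1)+1+[x_i=y_j]\big\}.
\]
Then $i+j-f(i,j)$ satisfies the usual recurrence for the edit distance, with the same boundary values.

The inequality $\ge$ is immediate. For the other direction, take an optimal alignment. Since matches do not cross, we may assume by symmetry that all partners of $\$x_i$ lie in $\$y_j$. If there are none, the alignment has size at most $f(i-1,j)$. Otherwise, deleting the matches of $\$y_j$ leaves at most $f(i-1,j-1)$ matches. If two matches are deleted, then $y_j$ is matched and its partner lies in $\$x_i$, so $x_i=y_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
If $x,y$ are $R$-dense, then $\tilde x,\tilde y$ are $2R$-dense over the enlarged alphabet. By Lemma~\ref{lem:tiskin}, it suffices to compute $\ell=\LCS(x,y)$.

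If one sequence is a subsequence of the other, we detect this in linear time. If both are shorter than $R$, we use dynamic programming. So assume that $\ell<\min\{|x|,|y|\}$ and that the alphabet is $[D]$ with $D\le R$. Let $m=|x|$ and $G=6R^2(D+2)+1$.

Using the gadgets of Section~\ref{sec:gadgets}, let $X$ have the blocks $P(x_1),\dots,P(x_m)$, with all $\gamma_i=G-1$. Let $Y$ have the cells $T(\{y_1\}),\dots,T(\{y_{|y|}\})$, with $2R$ toll cells before the first, between any two, and after the last. Both sequences have length $N\cdot\poly(R)$. Their runs are shorter than $6G$, so they are $\poly(R)$-dense. We show that
\begin{equation}\label{eq:equiv}
\LCS(X,Y)=\mu-(m-\ell)\qquad\text{and}\qquad\EDIT(X,Y)=|Y|-\mu+(m-\ell).
\end{equation}
Either value then determines $\ell$.

By Lemma~\ref{lem:clean}, the clean blocks of any alignment of $X$ and $Y$ give a common subsequence of $x$ and $y$. There are thus at most $\ell$ clean blocks, and at least $m-\ell$ defects. Hence $\LCS(X,Y)\le\mu-(m-\ell)$. By~\eqref{eq:edit}, also $\EDIT(X,Y)\ge|Y|-\mu+(m-\ell)$.

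For the reverse inequalities, let $z$ be a longest common subsequence of $x$ and $y$. We have $|y|<R(\ell+1)$, since otherwise the first $\ell+1$ symbols of $x$ could be matched in disjoint windows of $y$. Likewise $|x|<R(\ell+1)$. Apply Lemma~\ref{lem:gaps} to both sequences. We get an alignment of size $\ell$ in which neither sequence has $2R$ consecutive unmatched symbols.

Assign each matched symbol of $x$ to the cell of its partner. Assign each maximal stretch of unmatched symbols of $x$, in order, to toll cells immediately following the cell of the previous match, or to the initial toll cells if there is no previous match. Fewer than $2R(2R+1)$ cells lie between consecutive assigned cells, or at either end. Together with the separators, they contain at most $6R^2(D+2)=G-1$ zeros. This is therefore a placement of cost $m-\ell$, and Lemma~\ref{lem:place} completes the proof of~\eqref{eq:equiv}.
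\end{proof}

\end{document}
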